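\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,mathtools,hyperref}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calK}{\mathcal K}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\Mbar}{\overline{\mathcal M}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
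\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\dv}{div}

\title{Moduli of weighted stable fibrations and descent of stable reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ascher and Bejleri constructed reduction morphisms between moduli spaces of weighted stable elliptic surfaces, together with compatible forgetful morphisms to Hassett's spaces. We show that both kinds of morphism are instances of one theorem, valid in all dimensions. If the generic fiber of a locally stable family over a normal base dominates a stable pair, compatibly with the boundaries, then that pair extends to a stable family over the same base. The dominant map is proper over a fiberwise dense open subset of the target, and it is a morphism when the target is a curve. We deduce wall crossing, compatible with Hassett's, for stable pairs of any dimension fibered over curves. The main technical result is a sharp inequality between the $\kappa$ classes of the two families.
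\end{abstract}

\maketitle

\section{Introduction}

Many varieties of general type are studied through a map to a simpler variety, such as a pencil, a covering or a contraction. The source and the target each have a compact moduli space of stable pairs. It is natural to ask whether the map induces a morphism between these compactifications.

Ascher and Bejleri \cite{AB} answered this for elliptic surfaces with a section and $\calA$-weighted marked fibers. They showed that the fibration extends to every stable limit, and that its target is a weighted stable curve in the sense of Hassett \cite{Has}. Their main theorem \cite[Theorem 1.5]{AB} gives a chamber decomposition of the space of weights and, for $\calA\le\calB$, a commutative square of normalized moduli stacks
\begin{equation}\label{eq:square}
\vcenter{\xymatrix{\mathcal E_{v,\calB}\ar[r]\ar[d]&\mathcal E_{v,\calA}\ar[d]\\ \Mbar_{g,\calB}\ar[r]&\Mbar_{g,\calA}.}}
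\end{equation}
The horizontal arrows have since been constructed in all dimensions, by Ascher, Bejleri, Inchiostro and Patakfalvi \cite{ABIP} for klt pairs and by Meng and Zhuang \cite{MZ} for log canonical pairs. The construction of the vertical arrows relies on the section and on an explicit minimal model program for elliptic surfaces.

We prove a theorem that produces all four arrows and allows the source and the target to have any dimension. Write $A_{X,\Delta}$ for the log discrepancy. A dominant rational map $f:(X,\Delta)\dashrightarrow(Y,\Gamma)$ of log canonical pairs is \emph{log dominant} if
\begin{equation}\label{eq:star}
A_{X,\Delta}(\ord_E)\le A_{Y,\Gamma}(\ord_E|_{Y})
\end{equation}
for every prime divisor $E\subset X$ that does not dominate $Y$. Here $\ord_E|_Y$ is the restriction to the function field of $Y$. Lowering the weights and passing to the log canonical model is log dominant, and so is a fibration with weighted marked fibers. If $\Gamma=0$ and $Y$ has canonical singularities, every dominant rational map is log dominant. Definition \ref{def:dominant} extends the notion to non-normal pairs.

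\begin{theorem}[see Theorem \ref{thm:descent}]\label{intro:descent}
Let $(X,\Delta)\to B$ be a projective locally stable family over a normal variety with generic point $\eta$. Let $f:(X_\eta,\Delta_\eta)\dashrightarrow(Y_\eta,\Gamma_\eta)$ be a log dominant map to a stable pair. Then $(Y_\eta,\Gamma_\eta)$ extends uniquely to a stable family $(Y,\Gamma)\to B$.
\end{theorem}

Neither a blowup nor a ramified cover of $B$ is needed. When $f$ is birational this gives the reduction morphisms of \cite{ABIP,MZ}. Next we describe what becomes of $f$ on the boundary.

\begin{theorem}[see Theorem \ref{thm:broken} and Proposition \ref{prop:klt}]\label{intro:broken}
In Theorem \ref{intro:descent}, suppose that $X_\eta$ and $Y_\eta$ are normal.
\begin{enumerate}
\item There are open sets $V\subset X$ and $U\subset Y$, with $U$ dense in every fiber of $Y\to B$, such that $f$ restricts to a proper surjective morphism $V\to U$.
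\item If $Y_\eta$ is a curve, then $f$ is a morphism $X\to Y$.
\item If a closed fiber $(X_b,\Delta_b)$ is klt, then so is $(Y_b,\Gamma_b)$.
\end{enumerate}
\end{theorem}

For a stable family $(X,\Delta)\to B$ of relative dimension $n$ and a complete subvariety $T\subset B$ of dimension $j$, put $\kappa_X(T)=(K_{X/B}+\Delta)^{n+j}\cdot X_T$. The following inequality is the reason that the limit of $Y_\eta$ cannot move while the limit of $X_\eta$ stays fixed.

\begin{theorem}[see Theorem \ref{thm:kappa}]\label{intro:kappa}
In Theorem \ref{intro:broken}, suppose that $(X,\Delta)\to B$ is stable. Let $n=\dim X_\eta$ and $d=\dim Y_\eta$, and let $\vol(f)$ be the degree of $K_{X/B}+\Delta$ on a general fiber of $f$. Then
\[
\kappa_X(T)\ \ge\ \binom{n+j}{n-d}\vol(f)\,\kappa_Y(T)
\]
for every complete subvariety $T\subset B$ of dimension $j$.
\end{theorem}

The subvariety $T$ may lie entirely in the locus of degenerate fibers. Equality holds when $X$ is the product of $Y$ with a fixed stable pair.

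These results extend \eqref{eq:square} to fibrations over curves whose fibers are arbitrary. In Section \ref{sec:reduction} we attach to a family of such fibrations a normal stack $\calF_\calA$ for each admissible weight vector $\calA$. It parametrizes morphisms from stable pairs to $\calA$-stable curves.

\begin{theorem}[see Theorem \ref{thm:wall}]\label{intro:wall}
Fix a family of $\calB$-stable fibrations of any dimension over curves of genus $g$, and let $\calA\le\calB$ be admissible.
\begin{enumerate}
\item The stack $\calF_\calA$ is proper, and it is finite over the moduli stack of stable pairs.
\item There is a reduction morphism $\calF_\calB\to\calF_\calA$ lying over Hassett's morphism $\Mbar_{g,\calB}\to\Mbar_{g,\calA}$.
\item The universal families are related by a birational map over the $\calA$-stable curve. It is an isomorphism away from the fibers over the marked points whose weights were lowered.
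\item Every rational polytope of positive admissible weights has a finite rational chamber decomposition such that $\calF_\calA$ and its universal fibration depend only on the chamber.
\end{enumerate}
\end{theorem}

Part (4) uses the chambers of \cite{MZ}. We do not obtain equations for the walls in this generality, as \cite{AB} does for elliptic surfaces.

\subsection{An example}
Let $X\to B$ be a stable family of surfaces over a normal base. Suppose that $X_\eta$ is smooth and has a pencil of curves of genus $h$ over a curve $C_\eta$ of genus $g\ge2$. The pencil may have arbitrary singular fibers and need not have a section. Then $C_\eta$ extends to a stable curve $C\to B$, and the pencil extends to a morphism $X\to C$. If $X_b$ has only quotient singularities, then $C_b$ is smooth. Over every complete curve $T\subset B$ we have $K_{X_T/T}^3\ge 3(2h-2)K_{C_T/T}^2$.

\subsection{Applications and limitations}
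If a variety with good reduction at a point of a normal complex base dominates a variety of general type, then the canonical model of the latter has klt reduction at that point. For birational $f$, Theorem \ref{intro:kappa} shows that all $\kappa$ numbers are monotone under reduction morphisms.

Section \ref{sec:examples} shows that three natural strengthenings are false. Theorem \ref{intro:descent} fails over a nodal curve. It also fails if \eqref{eq:star} is required for only one divisor over each divisor of $Y$. Finally, Theorem \ref{intro:broken}(2) fails when the target is a surface.

\subsection{Previous results}
For covers of curves over a discrete valuation ring, the descent of stable reduction is classical; see Liu and Lorenzini \cite{LL}. La Nave \cite{LN}, Ascher and Bejleri \cite{AB} and Inchiostro \cite{Inc} treated elliptic surfaces. Inchiostro and Zhao \cite{IZ} construct moduli of log Calabi--Yau fibrations over curves. Patakfalvi \cite{Pat} studied the case in which the fibration is itself a stable family. To our knowledge, Theorem \ref{intro:descent} for general dominant maps is new.

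Condition \eqref{eq:star} is modeled on Campana's orbifold base. Theorem \ref{intro:broken}(1) is a version for degenerations of his theorem that fibrations of general type are almost holomorphic \cite{Cam}. The case $j=0$ of Theorem \ref{intro:kappa} is a form of Kawamata's product inequality for volumes \cite{Kaw}. Alexeev \cite{Ale} studies tautological classes and their compatibility with wall crossing. The idea of comparing a fibration with the stable reduction of its generic fiber, and then applying semipositivity, comes from work on the Iitaka conjecture; we follow Kov\'acs and Patakfalvi \cite{KP}. Our additional step is to show that the comparison is an equality over the generic points of the degenerate fibers of $Y$.

We work over $\C$. Varieties are irreducible and quasi-projective, and divisors have rational coefficients.

\subsection{Outline}
Section \ref{sec:prelim} lists the results that we use. Section \ref{sec:dominant} attaches an effective divisor to a log dominant map. In Section \ref{sec:broken} we assume that both families are given and prove Theorems \ref{intro:broken} and \ref{intro:kappa}. Section \ref{sec:stable} proves Theorem \ref{intro:descent}, Section \ref{sec:reduction} proves Theorem \ref{intro:wall}, and Section \ref{sec:examples} contains the counterexamples.

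\section{Log discrepancies, moduli of stable pairs, and semipositivity}\label{sec:prelim}

\subsection{Log discrepancies}
By a \textbf{valuation} of a function field we mean the trivial one or a positive rational multiple of a divisorial one. This class is closed under restriction to subfields. For a normal pair $(X,\Delta)$ set
\[
A_{X,\Delta}(c\ord_P)=c\,(1+a(P;X,\Delta)),
\]
where $a$ is the discrepancy. For a rational top form $\theta$ set $\ell_\theta(c\ord_P)=c(1+\ord_P\theta)$. Both functions are zero on the trivial valuation. We evaluate them on valuations of a larger field by restriction.

By the Riemann--Hurwitz formula, $\ell_\theta$ does not change when $\theta$ is pulled back to a finite extension. If $K_X=\dv\theta$ and $v$ has a center on $X$, then
\begin{equation}\label{eq:ell}
v(K_X+\Delta)=\ell_\theta(v)-A_{X,\Delta}(v).
\end{equation}
Passing to a log canonical model does not decrease log discrepancies \cite[Proposition 3.51]{KM}.

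\begin{lemma}[Negativity, {\cite[Lemma 3.39]{KM}}]\label{lem:neg}
Let $\mu$ be a projective birational morphism of normal varieties, and let $G$ be a $\Q$-Cartier divisor such that $-G$ is $\mu$-nef and $\mu_*G\ge0$. Then $G\ge 0$, and $\Supp G$ is a union of fibers of $\mu$.
\end{lemma}

\subsection{Moduli of stable pairs}
All families are projective and flat with connected fibers. A family of pairs $(X,\Delta)\to B$ over a reduced base is \textbf{locally stable} if its fibers are slc and
\[
L_X:=K_{X/B}+\Delta
\]
is $\Q$-Cartier \cite[Definition--Theorem 4.7]{Kol}. It is \textbf{stable} if $L_X$ is also relatively ample. The boundary may carry a marking $\Delta=\sum a_iD_i$, and isomorphisms are then required to respect it. We use the following facts from \cite[Chapter 4]{Kol}.
\begin{itemize}
\item Local stability and the divisor $L_X$ are compatible with base change. If $L_X$ is $\Q$-Cartier, then the set of slc fibers is open.
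\item If $B$ and the generic fiber are normal, then $X$ is normal.
\item If $B$ is smooth, then local stability means that $(X,\Delta+X_D)$ is slc for every simple normal crossing divisor $D\subset B$, where $X_D$ is the pullback of $D$. In particular, over a smooth base it passes to the normalization of $X$, with the conductor added to the boundary.
\end{itemize}

\begin{theorem}[\cite{Kol,KP}]\label{thm:moduli}
Stable families with fixed dimension, coefficients and volume are represented, on reduced bases, by a proper Deligne--Mumford stack with projective coarse space.
\end{theorem}

Such a stack has a finite cover by a scheme. Hence a stable pair over the function field of $B$ extends to a stable family over some smooth variety that is projective and generically finite over $B$. The diagonal is finite, so over a normal base an isomorphism between the generic fibers of two stable families extends uniquely.

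\subsection{Semipositivity}

\begin{theorem}\label{thm:pos}
Let $(X,\Delta)\to T$ be a stable family over a smooth projective curve.
\begin{enumerate}
\item \textup{(Fujino \cite[Theorem 1.11]{Fuj})} The divisor $L_X$ is nef.
\item \textup{(Patakfalvi--Xu \cite[Theorem 1.1]{PX})} If $\kappa_X(T)=0$, then $T$ maps to a point of the coarse moduli space.
\end{enumerate}
\end{theorem}

By (1), for a stable family over any base, $L_X$ has nonnegative degree on every complete curve.

\section{Log dominant maps}\label{sec:dominant}

\subsection{Definition and examples}

\begin{definition}\label{def:dominant}
Let $K$ be a function field over $\C$. A dominant rational map of projective log canonical pairs over $K$ is \textbf{log dominant} if it satisfies \eqref{eq:star}.

For slc pairs, equip the normalizations $\bar X$ and $\bar Y$ with the boundaries that include the conductors. A \textbf{log dominant map} then consists of log dominant maps from some of the components of $\bar X$, one map for each, to components of $\bar Y$. Every component of $\bar Y$ must occur as a target.
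\end{definition}

The condition is preserved by finite extensions of $K$. It is also preserved by adjoining a variable. Indeed, a new prime divisor $E$ dominates the old variety $X$. Its center on the target therefore lies in the smooth locus and outside the boundary, and the right side of \eqref{eq:star} is at least one.

\begin{example}\label{ex:dominant}
The following maps are log dominant.
\begin{enumerate}
\item The map from $(X,\Delta)$ to the log canonical model of $(X,\Delta')$, for $0\le\Delta'\le\Delta$.
\item Any dominant rational map to a variety with canonical singularities and empty boundary. Here the left side of \eqref{eq:star} is at most one and the right side is at least one.
\item Any surjective morphism to a smooth $Y$ with $\Delta\ge f^*\Gamma$.
\item A dominant rational map to a smooth curve $(C,\sum a_ip_i)$ such that every component $E$ of $f^*p_i$ satisfies
\[
1-\coeff_E\Delta\le(1-a_i)\coeff_E f^*p_i.
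\]
This holds in particular if $\coeff_E\Delta\ge a_i$.
\end{enumerate}
\end{example}

\subsection{The comparison divisor}\label{sec:setup}
Until the end of Section \ref{sec:broken} we fix a normal variety $B$, a locally stable family $(X,\Delta)\to B$ and a stable family $(Y,\Gamma)\to B$. Their generic fibers are normal of dimensions $n$ and $d$, and $f$ is a log dominant map between them. Let $k_f$ be the algebraic closure of $\C(Y)$ in $\C(X)$.

\begin{definition}
A \textbf{fiber model} of $f$ is a normal stable pair $(F,\Theta_F)$ over $k_f$, with function field $\C(X)$, such that $A_{X,\Delta}(\ord_E)\le A_{F,\Theta_F}(\ord_E)$ for every prime divisor $E\subset X$ that dominates $Y$. If $n=d$, then $F$ is a point.
\end{definition}

Given a fiber model, Theorem \ref{thm:moduli} provides a commutative diagram over $B$
\[
\xymatrix{X\ar@{-->}[d]_f&W\ar[l]_p\ar[r]^q\ar[dl]^h&Z\ar[d]^g\\ Y&&S\ar[ll]^\tau}
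\]
with the following properties. The varieties $S$ and $W$ are smooth, and $k_f\subset\C(S)$. The morphism $g:(Z,\Theta)\to S$ is a stable family with generic fiber $(F,\Theta_F)\otimes_{k_f}\C(S)$. The morphisms $\tau$ and $p$ are projective and generically finite, and $q$ is projective and birational. We have
\begin{equation}\label{eq:degree}
\deg\tau=[k_f:\C(Y)]\deg p.
\end{equation}

Choose nonzero top forms $\gamma$, $\alpha$ and $\beta$ for the extensions $\C(B)/\C$, $\C(Y)/\C(B)$ and $\C(X)/\C(Y)$. These forms and their products fix all absolute and relative canonical divisors below. Put $M=K_{Z/S}+\Theta$ and
\[
G=p^*L_X-h^*L_Y-q^*M.
\]
Thus $G$ is an actual $\Q$-divisor on $W$. For a valuation $w$ with a center on $W$, put
\[
\delta(w)=A_{Z,\Theta}(w)-A_S(w).
\]

\begin{lemma}\label{lem:formula}
We have $\delta(w)\ge0$. Equality holds if $w$ is given by a component of the preimage of a prime divisor of a smooth birational model of $S$. If the center of $w$ on $B$ is a smooth point, then
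\begin{equation}\label{eq:formula}
w(G)=A_{Y,\Gamma}(w)-A_{X,\Delta}(w)+\delta(w).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:ell},
\[
w(M)=\ell_{\gamma\wedge\alpha\wedge\beta}(w)-\ell_{\gamma\wedge\alpha}(w)-\delta(w).
\]
Since $M$ commutes with base change, $\delta$ is unchanged when $S$ is replaced by a higher smooth model and $Z$ by its pullback. If $w$ is trivial on $\C(S)$, then $\delta(w)=A_{Z,\Theta}(w)\ge0$. Otherwise we may assume that the center of $w$ on $S$ is a divisor $P$. Then $\delta(w)=A_{Z,\Theta+g^*P}(w)$. This is nonnegative by local stability, and it vanishes on the components of $g^*P$.

If the center on $B$ is a smooth point, then \eqref{eq:ell} also gives
\begin{align*}
w(L_X)&=\ell_{\gamma\wedge\alpha\wedge\beta}(w)-A_{X,\Delta}(w)-w(K_B),\\
w(L_Y)&=\ell_{\gamma\wedge\alpha}(w)-A_{Y,\Gamma}(w)-w(K_B).
\end{align*}
Subtracting yields \eqref{eq:formula}.
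\end{proof}

\begin{prop}\label{prop:effective}
The divisor $G$ is effective. The rational map $f:X\dashrightarrow Y$ is defined at every point of $p(W\setminus\Supp G)$.
\end{prop}

\begin{proof}
Let $W\to\hat X\to X$ be the Stein factorization of $p$. The divisors $h^*L_Y$ and $q^*M$ are nef by Theorem \ref{thm:pos}, so $-G$ is nef over $\hat X$. We check that its coefficients on $\hat X$ have the sign required by Lemma \ref{lem:neg}.

Let $w$ be given by a prime divisor of $\hat X$, with image $E\subset X$. Since $X\to B$ is equidimensional, the center of $w$ on $B$ has codimension at most one, so \eqref{eq:formula} applies. There are three cases.
\begin{itemize}
\item If $E$ lies over a prime divisor $D\subset B$, then $A_{X,\Delta}(w)=w(D)$ because $X_D$ is reduced. Local stability of $Y$ gives $A_{Y,\Gamma}(w)\ge w(D)$.
\item If $E$ dominates $B$ but not $Y$, then $A_{X,\Delta}(w)\le A_{Y,\Gamma}(w)$ by \eqref{eq:star}.
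\item If $E$ dominates $Y$, then $w(G)=A_{F,\Theta_F}(w)-A_{X,\Delta}(w)$.
\end{itemize}
In each case $w(G)\ge0$. Hence $G\ge0$, and $\Supp G$ is a union of fibers of $W\to\hat X$.

Let $\Phi$ be such a fiber, disjoint from $\Supp G$ and lying over $\hat x\in\hat X$ and $x\in X$. Then $h^*L_Y+q^*M$ is numerically trivial on $\Phi$, and so is each of its two nef summands. As $L_Y$ is ample over $B$, the morphism $h$ contracts $\Phi$. Hence $\hat X\dashrightarrow Y$ is defined at $\hat x$. By going down, $\calO_{\hat X,\hat x}\cap\C(X)=\calO_{X,x}$. So $f$ is defined at $x$.
\end{proof}

\subsection{The log canonical model of the generic fiber}

\begin{prop}\label{prop:model}
If $(X,\Delta)\to B$ is stable, then $f$ has a fiber model for which $G$ vanishes over the generic point of $Y$.
\end{prop}

\begin{proof}
We may assume $n>d$. Take a log resolution of $(X_\eta,\Delta_\eta)$ on which $f$ is a morphism. Give it the boundary consisting of the strict transform of $\Delta_\eta$ and the reduced exceptional divisor. Let $(\tilde F,\tilde\Theta)$ be its generic fiber over $Y$, viewed over $k_f$. The pullback $P$ of $L_X$ to $\tilde F$ is semiample and big, and $P\le K_{\tilde F}+\tilde\Theta$.

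For small rational $\epsilon>0$ the pair $(\tilde F,(1-\epsilon)\tilde\Theta)$ is klt and of log general type. It has a log canonical model by \cite{BCHM}, and this is a fiber model. The corresponding divisor $G$ is effective by Proposition \ref{prop:effective}. Restricting it to the generic fiber over $Y$ gives
\begin{equation}\label{eq:inclusion}
H^0\big(m(K_{\tilde F}+(1-\epsilon)\tilde\Theta)\big)\subset H^0(mP)\qquad\text{for all }m\ge1,
\end{equation}
where sections are regarded as rational functions.

Fix a small $\epsilon_0>0$ and a nonzero $s_0\in H^0(m_0(K_{\tilde F}+(1-\epsilon_0)\tilde\Theta))$. Let $s$ be a nonzero element of $H^0(m(K_{\tilde F}+\tilde\Theta))$. Apply \eqref{eq:inclusion} to $s^ks_0$, with $\epsilon=m_0\epsilon_0/(km+m_0)$. We obtain
\[
k(\dv s+mP)+(\dv s_0+m_0P)\ge0\qquad\text{for all }k\ge1.
\]
Hence $s\in H^0(mP)$. So $K_{\tilde F}+\tilde\Theta$ and $P$ have the same section ring.

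Let $\phi:\tilde F\to F$ be the birational contraction defined by $P$. Every component $E$ of $K_{\tilde F}+\tilde\Theta-P$ is $\phi$-exceptional, since otherwise $H^0(mP+E)\ne H^0(mP)$ for large divisible $m$. Therefore $P=\phi^*(K_F+\phi_*\tilde\Theta)$, and $(F,\phi_*\tilde\Theta)$ is the required fiber model.
\end{proof}

For this model the number in Theorem \ref{intro:kappa} is
\[
\vol(f)=[k_f:\C(Y)]\,(K_F+\Theta_F)^{n-d}>0.
\]

\section{Broken fibrations}\label{sec:broken}

We keep the notation of Section \ref{sec:setup}. When $X$ is stable we use the fiber model of Proposition \ref{prop:model}.

\begin{remark}\label{rem:reductions}
We will make two reductions repeatedly.
\begin{enumerate}
\item Near a closed point $b\in B$ we can make $(X,\Delta)$ stable. Add $\frac12H$ to the boundary, where $H$ is a sufficiently ample Cartier divisor whose restriction to $X_b$ is general, and shrink $B$. This preserves log dominance, and $(X_b,\Delta_b)$ stays klt if it was klt.
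\item Let $T\subset B$ be a closed subvariety. Replacing $B$ by $B\times\mathbb A^1$ if necessary, we may assume $T\ne B$. Choose a projective birational morphism $B'\to B$, with $B'$ smooth, and a prime divisor $D\subset B'$ with image $T$. Write $X'$ and $Y'$ for the pulled back families. We may choose $S$ to map to $Y'$. Then $W$ maps to $X'$ and $Y'$, and the divisor $G$ is the same over $B$ and over $B'$.
\end{enumerate}
\end{remark}

\subsection{Extending the map}

\begin{prop}\label{prop:zero}
Suppose that $(X,\Delta)\to B$ is stable. Let $D\subset B$ be a prime divisor and $\xi$ a generic point of $Y_D$. Then $\Supp G$ is disjoint from $h^{-1}(\xi)$.
\end{prop}

\begin{proof}
We work over a small neighborhood of $\xi$. Since $\xi$ has codimension one, $\tau$ is finite there. By Proposition \ref{prop:model}, every component of $q_*G$ is then a component of $g^*P$ for a divisor $P\subset S$ over $\xi$.

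Let $w$ be the valuation of such a component. Then $\delta(w)=0$ and $A_{Y,\Gamma}(w)=w(D)$. Local stability of $X$ gives $A_{X,\Delta}(w)\ge w(D)$. By \eqref{eq:formula} we get $q_*G\le0$. Over $Z$ the divisor $G$ is numerically equivalent to $p^*L_X$, so it is $q$-nef. Lemma \ref{lem:neg} gives $G\le0$ over our neighborhood, and Proposition \ref{prop:effective} gives $G\ge0$.
\end{proof}

\begin{theorem}\label{thm:broken}
There are open sets $V\subset X$ and $U\subset Y$, with $U$ dense in every fiber of $Y\to B$, such that $f:V\to U$ is a proper surjective morphism. If $d=1$, then $f$ is a morphism on all of $X$.
\end{theorem}

\begin{proof}
Let $\calG\subset X\times_BY$ be the closure of the graph of $f$. Let $\calG^\circ\subset\calG$ be the open subset over the domain of definition of $f$. Let $U$ be the complement in $Y$ of the image of $\calG\setminus\calG^\circ$, and let $V$ be its preimage in $\calG^\circ$. Then $V\to U$ is proper and surjective. We must show that $U$ contains every generic point $\xi$ of every closed fiber $Y_b$; that is, $\calG^\circ_\xi=\calG_\xi$.

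Apply both parts of Remark \ref{rem:reductions} with $T=\{b\}$. Let $\xi'$ be the generic point of $\overline{\{\xi\}}\times D\subset Y'$, and let $\calG'\subset X'\times_{B'}Y'$ be the closure of the graph. By Proposition \ref{prop:zero} over $B'$, the fiber of $W$ over $\xi'$ misses $\Supp G$. By Proposition \ref{prop:effective} over $B$, its image in $X$ lies in the domain of $f$. Over that domain $\calG'$ is the base change of $\calG$. Since $W\to\calG'$ is surjective, it follows that
\[
\calG'_{\xi'}=\calG^\circ_\xi\otimes_{k(\xi)}k(\xi').
\]
Thus $\calG^\circ_\xi$ is proper, so it is open and closed in $\calG_\xi$.

It remains to see that $\calG^\circ_\xi$ meets each connected component of $\calG_\xi$. Let $\calG^\nu\to\hat Y\to Y$ be the Stein factorization of the normalization of $\calG$. A given connected component contains the image of the fiber of $\calG^\nu$ over some point $\hat\xi\in\hat Y$ above $\xi$.

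The valuation $\ord_{\xi'}$ has center $\xi$ on the normal variety $Y$. It therefore has an extension to $\C(\hat Y)$ with center $\hat\xi$, because the group of a Galois closure acts transitively on the points above $\xi$. Extend it further to $\C(X)$. The center of this extension on $\calG'$ lies in $\calG'_{\xi'}$. So its center on $\calG$ lies both in $\calG^\circ_\xi$ and in the given component.

Finally, let $d=1$ and suppose that $f$ is not defined at a closed point $x\in X_b$. By Zariski's main theorem, the fiber of $\calG$ over $x$ has positive dimension. It then contains a component of $Y_b$, and so it meets $U$. This contradicts the definition of $U$.
\end{proof}

\begin{prop}\label{prop:klt}
If a closed fiber $(X_b,\Delta_b)$ is klt, then so is $(Y_b,\Gamma_b)$.
\end{prop}

\begin{proof}
Apply Remark \ref{rem:reductions} with $T=\{b\}$, replace $B$ by $B'$, and localize at the generic point of $D$. By inversion of adjunction \cite[Theorem 5.50]{KM}, the only divisor with log discrepancy zero for $(X,\Delta+X_D)$ is $X_D$.

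Let $u$ be a divisorial valuation with $A_{Y,\Gamma+Y_D}(u)=0$. By Lemma \ref{lem:formula} it has an extension $w$ with $\delta(w)=0$. Then
\[
0\le w(G)=A_{Y,\Gamma+Y_D}(w)-A_{X,\Delta+X_D}(w)=-A_{X,\Delta+X_D}(w).
\]
So $u$ is proportional to the restriction of $\ord_{X_D}$. Hence $(Y,\Gamma+Y_D)$ has exactly one divisor with log discrepancy zero. It is therefore plt with $Y_D$ irreducible, and adjunction shows that $(Y_b,\Gamma_b)$ is klt.
\end{proof}

\subsection{The inequality of $\kappa$ classes}

\begin{theorem}\label{thm:kappa}
Suppose that $(X,\Delta)\to B$ is stable, and let $T\subset B$ be a complete subvariety of dimension $j$. Then $\kappa_X(T)\ge\binom{n+j}{n-d}\vol(f)\,\kappa_Y(T)$.
\end{theorem}

\begin{proof}
Choose $D\subset B'$ as in Remark \ref{rem:reductions}(2); it is projective. Let $H$ be ample on $B'$ and put $c=H^{\dim D-j}$. We omit pullbacks from the notation. We claim that every component $E$ of the pullback $W_D$ of $D$ satisfies
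\begin{equation}\label{eq:component}
L_X^{n+j}\cdot c\cdot E\ \ge\ \binom{n+j}{n-d}\,M^{n-d}\cdot L_Y^{d+j}\cdot c\cdot E.
\end{equation}
All divisors in these products are nef on $E$.

Suppose that $E$ does not dominate a component of $Y'_D$. Its image in $Y'$ has dimension less than $d+\dim D$, so the right side is zero and the claim holds. Otherwise $E\not\subset\Supp G$ by Proposition \ref{prop:zero}, and
\begin{equation}\label{eq:restriction}
L_X|_E=(M+L_Y)|_E+G|_E\qquad\text{with }G|_E\ge0.
\end{equation}
Writing $N=M+L_Y$, we get
\[
(L_X^{n+j}-N^{n+j})\cdot c\cdot E=\sum_{i=0}^{n+j-1}L_X^i\cdot N^{n+j-1-i}\cdot c\cdot G|_E\ge0.
\]
The binomial expansion of $N^{n+j}$ now gives \eqref{eq:component}.

Sum over the components of $W_D$ with their multiplicities. The cycle $c\cdot D$ pushes forward to $e[T]$ for some $e>0$. By the projection formula, the left sides add up to $e\deg p\cdot\kappa_X(T)$. The right sides add up to
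\[
\binom{n+j}{n-d}(K_F+\Theta_F)^{n-d}\cdot e\deg\tau\cdot\kappa_Y(T).
\]
The theorem follows from \eqref{eq:degree}.
\end{proof}

\begin{cor}\label{cor:rigid}
Suppose that $(X,\Delta)\to B$ is stable and $d=1$. Let $T_0\subset B$ be a complete curve that maps to a point of the coarse moduli space of the fibers of $(X,\Delta)$. Then both families and the morphism $f$ become constant over a finite cover of $T_0$.
\end{cor}

\begin{proof}
Theorem \ref{thm:kappa} gives $\kappa_Y(T_0)=0$. By Theorem \ref{thm:pos}, both families become products $X_b\times T$ and $Y_b\times T$ over a smooth finite cover $T$ of $T_0$. By Theorem \ref{thm:broken} we have morphisms $f_t:X_b\to Y_b$ for $t\in T$.

Let $X_1$ be a component of $X_b$ that is not contracted to a point by $f_t$. This condition is numerical, so it does not depend on $t$. Choose $D\to T_0$ as in the previous proof, and let $D_1$ be a component of $D\times_{T_0}T$ that dominates $D$. By \eqref{eq:restriction}, the divisor $L_X-f^*L_Y$ is pseudoeffective on $X_1\times D_1$.

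Intersect it with the curves $\{x\}\times\Sigma$, where $x\in X_1$ is general and $\Sigma\subset D_1$ is a general complete intersection curve. The degree of $L_X$ on these curves is zero, so the degree of the nef divisor $f^*L_Y$ is zero as well. Hence $f_t|_{X_1}$ does not depend on $t$. Each maximal connected union of contracted components meets such an $X_1$, so its image is constant too.
\end{proof}

\section{Stable reduction}\label{sec:stable}

We no longer assume that $Y_\eta$ extends over $B$, and the generic fibers may be non-normal.

\begin{theorem}\label{thm:descent}
Let $(X,\Delta)\to B$ be a locally stable family over a normal variety. Let $f$ be a log dominant map from its generic fiber to a stable pair $(Y_\eta,\Gamma_\eta)$. Then $(Y_\eta,\Gamma_\eta)$ extends uniquely to a stable family over $B$.
\end{theorem}

\begin{proof}
Uniqueness follows from Theorem \ref{thm:moduli}, so the question is local on $B$. By Remark \ref{rem:reductions}(1) we may assume that $(X,\Delta)\to B$ is stable.

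\smallskip\noindent\textbf{Step 1:} \emph{The moduli maps contract the exceptional curves of an alteration.}
Choose a smooth variety $B_1$, projective and generically finite over $B$, over which $Y_\eta$ extends to a stable family $Y_1$. Put $X_1=X\times_BB_1$. We may assume that the components of both generic fibers are geometrically irreducible. As $B_1$ is smooth, the normalizations $\bar X_1$ and $\bar Y_1$ are disjoint unions of stable families.

Let $T\subset B_1$ be a complete curve contracted to a point $b\in B$. Over $T$ the divisor $L_{X_1}$ is pulled back from $X_b$. So $\kappa(T)=0$ for every component of $\bar X_1$. By Theorem \ref{thm:kappa}, the same holds for every component of $\bar Y_1$. Summing over these components gives $\kappa_{Y_1}(T)=0$. By Theorem \ref{thm:pos}(2), the coarse moduli maps of all these families contract $T$. They therefore factor through the Stein factorization of $B_1\to B$.

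\smallskip\noindent\textbf{Step 2:} \emph{Extension over a finite cover.}
Pull back finite covers of the moduli stacks by schemes, and enlarge the function field. We obtain a finite Galois cover $B'\to B$, with $B'$ normal, over which $Y_\eta$ extends to a stable family $Y'$. The components of the normalizations of both generic fibers also extend to stable families over $B'$.

Put $X'=X\times_BB'$. The latter extensions are the components of the normalizations $\bar X'$ and $\bar Y'$. Indeed, they agree with them over the smooth locus of $B'$, by uniqueness. So they agree outside subsets of codimension two, compatibly with the relatively ample log canonical divisors, and hence everywhere.

\smallskip\noindent\textbf{Step 3:} \emph{Descent.}
Let $\Lambda$ be the Galois group. By uniqueness it acts on $Y'$. It also acts on $X'$ and on both normalizations, and $f$ is equivariant.

Suppose that $\sigma\in\Lambda$ fixes a closed point $b'\in B'$. Then $\sigma$ acts trivially on $X'_{b'}$, because $X'$ is pulled back from $B$. It also acts trivially on $\bar X'_{b'}$, which is reduced and maps birationally to $X'_{b'}$. By Theorem \ref{thm:broken}, $f$ maps an open subset of $\bar X'_{b'}$ onto a dense subset of $\bar Y'_{b'}$. Hence $\sigma$ acts trivially on $\bar Y'_{b'}$, and therefore on $Y'_{b'}$.

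Let $\calM$ be the moduli stack containing $Y_\eta$. We have shown that the morphism $[B'/\Lambda]\to\calM$ defined by $Y'$ is trivial on stabilizers. Its relative coarse space \cite[Theorem 3.1]{AOV} then has trivial stabilizers, so it equals $B'/\Lambda=B$. The resulting morphism $B\to\calM$ gives the required family.
\end{proof}

By uniqueness, the theorem also holds when $B$ is a normal Deligne--Mumford stack of finite type.

\section{Reduction morphisms}\label{sec:reduction}

\subsection{Weighted stable fibrations}

\begin{definition}
Let $\calB=(b_1,\dots,b_r)$ be rational with $0<b_i\le1$. A \textbf{$\calB$-stable fibration} consists of a normal stable pair $(X,\Delta+F_\calB)$, where $F_\calB=\sum b_iF_i$, and a surjective morphism $f:X\to C$ to a smooth projective curve with distinct points $p_1,\dots,p_r$. We require that:
\begin{enumerate}
\item $F_i$ is an effective integral divisor supported in $f^{-1}(p_i)$;
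\item every component of $f^{-1}(p_i)$ lies in $F_i$ or in $\lfloor\Delta\rfloor$.
\end{enumerate}
\end{definition}

For the elliptic surfaces of \cite{AB}, $\Delta$ is the sum of the section and the fiber components that always have coefficient one.

Fix a $\calB$-stable fibration over a function field $K$, that is, the generic member of an irreducible family. Let $g$ be the genus of $C$. A rational vector $0\le\calA\le\calB$ is \textbf{admissible} if $2g-2+\sum a_i>0$ and $(X,\Delta+F_\calA)$ has a log canonical model $X_\calA$. As usual, the model is computed on a log resolution whose exceptional divisors have coefficient one. Markings of weight zero are forgotten.

\begin{lemma}\label{lem:admissible}
If $2g-2+\sum a_i>0$, then $(X,\Delta+F_\calA)$ is of log general type. If moreover all $a_i$ are positive, then $\calA$ is admissible. For admissible $\calA$, the map $X_\calA\dashrightarrow(C,\sum a_ip_i)$ is a log dominant morphism.
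\end{lemma}

\begin{proof}
On the log resolution, every component of the fiber over $p_i$ has coefficient at least $a_i$. So the map to $(C,\sum a_ip_i)$ is log dominant by Example \ref{ex:dominant}(4). The generic fiber of $(X,\Delta)\to C$ is a fiber model for it.

Spread out over a variety with function field $K$, and apply Proposition \ref{prop:effective}. Over $K$, the pullback of the log canonical divisor of the resolution is the sum of an effective divisor and the nef and big divisor $h^*L_C+q^*M$. This proves the first claim. The second then follows from \cite[Theorem 1.1]{MZ}: log canonical models continue to exist when weights are lowered to positive values within the big range.

The divisors of $X_\calA$ keep their coefficients, so $X_\calA\dashrightarrow C$ is log dominant. It is a morphism by Theorem \ref{thm:broken}.
\end{proof}

Weights equal to zero are also allowed whenever the log canonical model is known to exist, for instance for klt pairs or in dimension at most three.

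\begin{definition}
Let $\calK_\calA$ be the stack of marked stable pairs containing $X_\calA$. Let $\calH_\calA\to\calK_\calA\times\Mbar_{g,\calA}$ be the stack of morphisms from the universal stable pair to the universal curve. It is a separated Deligne--Mumford stack, locally of finite type. We define $\calF_\calA$ to be the normalization of the closure in $\calH_\calA$ of the point $X_\calA\to C$.
\end{definition}

\subsection{Wall crossing}

\begin{theorem}\label{thm:wall}
The stacks $\calF_\calA$ have properties \textup{(1)--(4)} of Theorem \ref{intro:wall}.
\end{theorem}

\begin{proof}
(1) Choose a normal projective variety $B$, with function field finite over $K$, over which $X_\calA$ extends to a stable family. By Theorem \ref{thm:descent} the weighted curve extends, and by Theorem \ref{thm:broken} so does the morphism to it. We get a morphism $B\to\calH_\calA$. Its image is closed and proper, and it is the closure that defines $\calF_\calA$. Hence $\calF_\calA$ is proper.

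Corollary \ref{cor:rigid}, applied over $B$, shows that $\calF_\calA\to\calK_\calA$ contracts no curve. This morphism is also representable. Indeed, an automorphism of a surjective fibration that is trivial on the total space is trivial on the base curve. So it is finite.

(2) Let $B\to\calF_\calB$ be an irreducible affine \'etale chart, with family $\mathcal X_\calB\to\mathcal C_\calB$. By Example \ref{ex:dominant}(1) and Theorem \ref{thm:descent}, the $\calA$-weighted log canonical model of the generic fiber extends to a stable family $\mathcal X_\calA\to B$. Let $\mathcal C_\calB\to\mathcal C_\calA$ be Hassett's contraction \cite[Section 4]{Has}. By Lemma \ref{lem:admissible} and Theorem \ref{thm:broken}, the right vertical map in
\[
\xymatrix{\mathcal X_\calB\ar@{-->}[r]\ar[d]&\mathcal X_\calA\ar[d]\\ \mathcal C_\calB\ar[r]&\mathcal C_\calA}
\]
is a morphism. By uniqueness these families glue to a morphism $\calF_\calB\to\calH_\calA$. It dominates the closure that defines $\calF_\calA$, so it lifts to the normalization. By construction it lies over Hassett's morphism.

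(3) Let $\mathcal C^\circ\subset\mathcal C_\calA$ be the complement of the images of the sections $p_i$ with $a_i<b_i$. The generic fiber of $\mathcal X_\calA\to B$ maps to the curve, so it is also the log canonical model relative to the curve. No weight changes over $\mathcal C^\circ$. Hence the two pairs agree over $\mathcal C^\circ$ above the generic point of $B$.

Now localize at the generic point of a divisor $D\subset B$, and add the fiber over $D$ to both boundaries. Both pairs are then the log canonical model over $\mathcal C^\circ$ of a common log resolution, so they agree again. Thus the two families over $\mathcal C^\circ$ are isomorphic in codimension one. They are normal and their relatively ample log canonical divisors correspond, so they are isomorphic.

(4) Let $B$ be a normal projective variety that surjects onto $\calF_\calB$. By \cite[Theorem 1.2]{MZ}, the polytope has a finite rational polyhedral decomposition such that the marked family $\mathcal X_\calA\to B$ is constant on each open cell. Refine it by the hyperplanes $\sum_{i\in I}a_i=1$. Then $\mathcal C_\calA\to B$ is constant on each cell as well \cite[Section 5]{Has}. So is the morphism between the two families, since it is determined by the generic fiber.

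Let $\calA$ and $\calA'$ lie in the same cell. The universal fibration over $\calF_\calA$ becomes $\calA'$-stable after the proper surjective base change $B\to\calF_\calA$. Local stability can be tested on discrete valuation rings, and after finite extensions of them \cite[Definition--Theorem 4.7]{Kol}. So that fibration is itself $\calA'$-stable. This gives a morphism $\calF_\calA\to\calF_{\calA'}$, and exchanging $\calA$ and $\calA'$ gives its inverse.
\end{proof}

\section{Necessity of the hypotheses}\label{sec:examples}

\begin{example}[Normality of the base]
Take smooth families $C_1$ and $C_2$ of genus two curves over a smooth curve with two points $s$ and $t$. Choose them so that
\[
C_{1,s}\cong C_{2,t},\qquad C_{2,s}\cong C_{1,t},\qquad C_{1,s}\not\cong C_{1,t}.
\]
Their fiber product has isomorphic fibers over $s$ and $t$. Gluing these fibers gives a smooth stable family over an irreducible nodal curve. Its generic fiber dominates the generic fiber of $C_1$. The latter has different limits along the two branches of the node, so it does not extend. For birational maps, normality is necessary by \cite{ABIP}.
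\end{example}

\begin{example}[The condition on all divisors]
Any six distinct points $p_i\in\PP^1$ are the branch points of a simply branched cover $\PP^1\to\PP^1$ of degree four. Give the source the empty boundary and the target the boundary $\frac12\sum p_i$. The target is stable. Inequality \eqref{eq:star} holds at the ramification point over each $p_i$, but not at the other points over $p_i$.

Choose such a cover over the function field of a projective curve $T$, with non-isotrivial target. Let $B$ be a normal affine cone over $T$. The source extends to the locally stable family $\PP^1\times B$. The moduli map of the target is constant along the rulings but not constant on $B$, so it does not extend to the vertex.
\end{example}

\begin{example}[Targets of dimension two]
Take a one-parameter degeneration of elliptic surfaces in which lowering the weights across a wall of type $\mathrm{W}_{\mathrm{II}}$ produces La Nave's flip; see \cite[Theorem 7.1.2]{LN} and \cite[Section 8]{AB}. The identity of the generic fiber is log dominant. Its extension to the two stable families is the flip, which is not a morphism.
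\end{example}

\end{document}
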